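# The Prym–Green conjecture fails in every genus $2^k\ge 8$, and $\overline{\mathcal R}_{16}$ is of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a duality for the middle syzygies of paracanonical curves of even genus $g$. For Prym-canonical curves with $4\mid g$ the duality is skew-symmetric. We deduce that the number of extra syzygies of a general such curve is odd exactly when $g$ is a power of two. The Prym–Green conjecture therefore fails in every genus $8,16,32,\dots$. This rules out the Koszul divisor approach to the Kodaira dimension of $\overline{\mathcal R}_{16}$. By a different method we prove that $\overline{\mathcal R}_{16}$ is of general type, which settles the last open case with $g\ge13$. No computer calculation is used.

## 1. Introduction

We work over $\mathbb C$. Let $\mathcal R_g$ be the moduli space of Prym curves $(C,\eta)$, where $C$ is a smooth curve of genus $g$ and $\eta$ is a line bundle of order two. Farkas and Ludwig [FL] studied two linked problems about it.

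**Syzygies.** The *Prym–Green conjecture* [FL, Conjecture 0.7] predicts that a general Prym-canonical curve $(C,K_C\otimes\eta)$ has a natural minimal resolution. Let $g=2m\ge6$. For nontrivial $\xi\in\operatorname{Pic}^0(C)$ put
$$\nu(C,\xi)=\dim K_{m-3,2}(C,K_C\otimes\xi).$$
In even genus the conjecture says that $\nu(C,\eta)=0$ for general $(C,\eta)$. The following was known.

- Farkas and Kemeny [FK] proved the conjecture in odd genus.
- Chiodo, Eisenbud, Farkas and Schreyer [CEFS] verified it by computer for even $g\le18$, except for $g=8,16$, where their examples had extra syzygies. They suggested that it might fail whenever $8\mid g$, or whenever $g$ is a power of two.
- Colombo, Farkas, Verra and Voisin [CFVV] proved that it fails for $g=8$, using geometry special to that genus.
- Payne and Willwacher [PW] verified it by computer for even $g$ with $20\le g\le30$. They list the failure in genus $16$, and the existence of further exceptional genera, as open.

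**Kodaira dimension.** The space $\overline{\mathcal R}_g$ is of general type for $g=14$ and $g\ge17$ by Farkas–Ludwig [FL], for $g=15$ by Bruns [Br], and for $g=13$ by Farkas–Jensen–Payne [FJP]. The argument of [FL] in genus $16$ requires the Prym–Green conjecture, and that case remained open; see [FJP, §1.1].

### Results

Let $g=2m\ge 6$, and write $C_j$ for the $j$-th symmetric product. Call a pair $(C,\xi)$ with $\xi\in\operatorname{Pic}^0(C)$ **good** if $C$ has no $g^1_m$ and $\xi\notin C_{m-1}-C_{m-1}$. This condition is invariant under $\xi\mapsto\xi^{-1}$. It holds on $\mathcal R_g$ outside codimension two (Lemma 2.1).

**Theorem A.** *Let $g\ge8$ be divisible by $4$, and let $(C,\eta)$ be a good Prym curve of genus $g$. Then $\nu(C,\eta)$ is odd if and only if $g$ is a power of two. In particular, for $g=2^k\ge8$,*
$$K_{g/2-3,\,2}(C,K_C\otimes\eta)\neq0\qquad\text{for every }(C,\eta)\in\mathcal R_g ,$$
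*and the Prym–Green conjecture is false in all these genera.*

The mechanism is the following duality.

**Theorem B.** *Let $g=2m\ge6$.*

1. *If $(C,\xi)$ is good, there is a natural perfect pairing between $K_{m-2,1}(C,K_C\otimes\xi)$ and $K_{m-3,2}(C,K_C\otimes\xi^{-1})$, with values in a line. In particular $\nu(C,\xi)=\nu(C,\xi^{-1})$.*
2. *In a family of good Prym curves over a smooth base, $K_{m-2,1}$ and $K_{m-3,2}$ are locally the pointwise kernel and cokernel of a square matrix of regular functions. The matrix is skew-symmetric if $m$ is even and symmetric if $m$ is odd.*

By Theorem A, the Koszul divisor intended for genus $16$ does not exist. The expected consequence holds nevertheless.

**Theorem C.** *$\overline{\mathcal R}_{16}$ is of general type. Hence, by the results quoted above, $\overline{\mathcal R}_g$ is of general type for every $g\ge13$.*

Theorem A and the known computations suggest that the powers of two are the only exceptions to the Prym–Green conjecture. We do not prove this.

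### Methods

For Theorem B we express the two Koszul groups as cohomology groups of a twist of the normal bundle $N$ of $C_m$ in the Jacobian. Serre duality exchanges $N$ and $\bigwedge^{m-1}N$. We build a complex with cohomology sheaves $\bigwedge^iN$ and show that the contributions of the intermediate exterior powers cancel. The use of symmetric products to compute syzygies goes back to Voisin [Vo] and Ein–Lazarsfeld [EL]. The invariance of parity is in the spirit of Mumford's theorem on theta characteristics [Mu]. We determine the parity by evaluating a determinant line bundle on a bielliptic involution.

For Theorem C we use, as in [FL], the map $\overline{\mathcal R}_{16}\to\overline{\mathcal M}_{31}$ given by the double cover. Its image lies inside the Hurwitz divisor (compare [AF]), so that divisor cannot simply be pulled back. We bound its multiplicity along the image and use the leading term of its equation instead. Sections 6 and 7 use only Lemma 2.1 from the earlier sections.

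## 2. Preliminaries

Throughout, $g=2m\ge6$ and $n=g-1$. Let $\mathsf R_g$ be the smooth irreducible Deligne–Mumford stack of Prym curves with a chosen isomorphism $\eta^{2}\cong\mathcal O$. The determinant of the Hodge bundle is denoted by $\lambda$.

**Lemma 2.1.** *The Prym curves that are not good form a closed substack of codimension at least two. For a general Prym curve there are only finitely many $(Z,Y)\in C_m\times C_m$ with $\eta\cong\mathcal O(Z-Y)$.*

*Proof.* Closedness is clear. Curves with a $g^1_m$ depend on at most $2g+2m-5=3g-5$ moduli.

Suppose $\eta\cong\mathcal O(Z-Y)$, where $Z,Y$ are disjoint effective divisors of degree $d$. A function with divisor $2Z-2Y$ has degree $2d$ and total ramification $2g-2+4d$. At least $2d$ of this lies over $\{0,\infty\}$, so there are at most $2g-2+2d$ other branch points. The function is determined up to scaling. By the Riemann existence theorem, the tuples $(C,\eta,Z,Y)$ therefore depend on at most $2g+2d-3$ parameters. This number is at most $3g-5$ for $d\le m-1$, and equals $3g-3$ for $d=m$. ∎

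Let $(C,\xi)$ be good. Put $L=K_C\otimes\xi$ and $V=H^0(L)$, so that $\dim V=n$. For every effective divisor $Z$ of degree $j\le m-1$ we have $H^0(\xi^{-1}(Z))=0$, or equivalently $H^1(L(-Z))=0$. So there is an exact sequence of vector bundles on $C_j$,
$$0\to M_j\to V\otimes\mathcal O\to L^{[j]}\to0 ,$$
where $M_j$ has fibre $H^0(L(-Z))$ and $L^{[j]}$ has fibre $H^0(L|_Z)$. Since $M_j$ has rank $2m-1-j$,
$$\textstyle\bigwedge^mM_j^\vee\cong(\det V)^{-1}\otimes\bigwedge^{m-1-j}M_j\otimes\det L^{[j]}.\tag{2.1}$$

We use two standard facts (see for instance [EL]). First, for a line bundle $A$ on $C$, the bundle $\det A^{[j]}$ is the alternating part of the direct image of $A^{\boxtimes j}$. Hence
$$\textstyle R\Gamma(C_j,\det A^{[j]})=\bigwedge^jH^0(A)\qquad\text{if }H^1(A)=0.\tag{2.2}$$
Second, as $H^1(L)=0$,
$$\textstyle K_{m-2,1}(C,L)=H^0(\bigwedge^{m-2}M_1\otimes L)\big/\bigwedge^{m-1}V,\qquad K_{m-3,2}(C,L)=H^1(\bigwedge^{m-2}M_1\otimes L).\tag{2.3}$$
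The bundle in (2.3) has Euler characteristic $\frac{2m-1}{m-1}\binom{2m-2}{m-2}=\binom{2m-1}{m-1}$. So both groups have dimension $\nu(C,\xi)$.

## 3. The duality

Let $\pi:\mathcal C\to S$ and $\xi$ be a family of good pairs over a smooth affine variety $S$, possibly a point. All products are taken over $S$.

### 3.1. A filtered complex on the symmetric product

Let $X=\mathcal C_m$. Let $\mathcal D\subset X\times\mathcal C$ be the universal divisor and $q:X\times\mathcal C\to X$ the projection. Every $D\in C_m$ has $h^0(D)=1$ and $h^1(D)=m$. Thus $q_*\mathcal O(\mathcal D)=\mathcal O_X\cdot e$, where $e$ is the canonical section, and
$$N=R^1q_*\mathcal O(\mathcal D)$$
is locally free of rank $m$. Since $q_*\mathcal O_{\mathcal D}(\mathcal D)=T_{X/S}$, there is an exact sequence
$$0\to T_{X/S}\to R^1\pi_*\mathcal O\otimes\mathcal O_X\to N\to0 .$$
Consequently
$$\det N=\omega_{X/S}\otimes\lambda^{-1}.\tag{3.1}$$

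Represent $Rq_*\mathcal O(\mathcal D)$ by a complex of vector bundles $E=[E^0\to E^1]$. This can be done canonically and compatibly with base change: embed $\mathcal O(\mathcal D)$ as a subbundle of $q^*(q_*\omega_q^2)^\vee\otimes\omega_q^2(\mathcal D)$, and apply $q_*$ to the map onto the quotient.

Let $\Sigma_j=\operatorname{Sym}^jE$ be the graded symmetric power. Its term in degree $i$ is $\operatorname{Sym}^{j-i}E^0\otimes\bigwedge^iE^1$, for $0\le i\le j$. Locally, $E$ is the sum of $\mathcal O\oplus N[-1]$ and a contractible complex. Therefore
$$\textstyle\mathcal H^i(\Sigma_j)=e^{j-i}\cdot\bigwedge^iN\qquad(0\le i\le j).$$
Multiplication by $e$ gives inclusions $\Sigma_0\subset\Sigma_1\subset\cdots$ with locally free quotients, and
$$\textstyle\Sigma_j/\Sigma_{j-1}\simeq\bigwedge^jN[-j].$$

Let $\mathcal W=\tau_{\ge m}\Sigma_{2m-2}$. This is a quotient complex of $\Sigma_{2m-2}$ that is zero in degrees below $m$. Since $N$ has rank $m$, we have $\mathcal W\simeq\det N[-m]$. Multiplication gives a graded-symmetric map of complexes
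$$\Sigma_{m-1}\otimes\Sigma_{m-1}\to\Sigma_{2m-2}\to\mathcal W.\tag{3.2}$$
It vanishes on $\Sigma_i\otimes\Sigma_j$ when $i+j<m$, for degree reasons. On the graded pieces it induces the wedge product $\bigwedge^iN\otimes\bigwedge^{m-i}N\to\det N$.

For a line bundle $\alpha$ on $\mathcal C$, let $\alpha^{(m)}$ be the descent of $\alpha^{\boxtimes m}$ to $X$. Put
$$F_j(\xi)=R\Gamma\big(X,\Sigma_j\otimes(\xi^{-1})^{(m)}\big),\qquad 0\le j\le m-1 .$$
We realize these as Čech complexes for a fixed finite affine cover, so that $F_0\subset\dots\subset F_{m-1}$. They are perfect complexes over $S$, and their formation commutes with base change.

Let $T$ be the truncation $\tau_{\ge2m}$ of the Čech complex of $\mathcal W$. By (3.1), $T\simeq\lambda^{-1}[-2m]$. Cup product and (3.2) give a chain map
$$b:F_{m-1}(\xi)\otimes F_{m-1}(\xi^{-1})\to T .$$

**Lemma 3.1.** *The map $b$ vanishes on $F_i(\xi)\otimes F_j(\xi^{-1})$ when $i+j<m$. For $0\le i\le j\le m-1$ it induces a perfect pairing*
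$$(F_j/F_i)(\xi)\otimes(F_{m-1-i}/F_{m-1-j})(\xi^{-1})\to\lambda^{-1}[-2m].$$

*Proof.* The vanishing holds already for (3.2). For $j=i+1$ the pairing is Serre duality between $\bigwedge^{j}N\otimes(\xi^{-1})^{(m)}$ and $\bigwedge^{m-j}N\otimes\xi^{(m)}$. The general case follows by induction on $j-i$ and the five lemma. ∎

### 3.2. A second description

For $j\le m-1$, let $Q_j$ be the pullback of $M_j^\vee$ to the ordered product $\mathcal C^j$. Its fibre at $(x_1,\dots,x_j)$ is $H^1(\xi^{-1}(x_1+\dots+x_j))$. It is a quotient of $Q_0=V^\vee$.

**Lemma 3.2.** *There are natural isomorphisms*
$$\textstyle F_j(\xi)[m]\simeq R\Gamma(\mathcal C^j,\bigwedge^mQ_j)^{\mathfrak S_j}=R\Gamma(\mathcal C_j,\bigwedge^mM_j^\vee).$$
*For $i\le j$, the inclusion $F_i\subset F_j$ corresponds to pullback from $\mathcal C^i$ to $\mathcal C^j$, followed by the surjection $\bigwedge^mQ_i\to\bigwedge^mQ_j$ and averaging over $\mathfrak S_j$.*

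*Proof.* On $\mathcal C^m\times\mathcal C^j$, with coordinates $(y_a;x_c)$, consider the $\mathfrak S_m\times\mathfrak S_j$-equivariant line bundle
$$\mathcal L_j=(\xi^{-1})^{\boxtimes m}\Big(\sum_{a,c}\{y_a=x_c\}\Big).$$
We compute the invariant part of its cohomology in two ways, using the Künneth formula.

Its derived direct image on $\mathcal C^m$ is the pullback of $E^{\otimes j}\otimes(\xi^{-1})^{(m)}$. Taking cohomology and invariants gives $F_j(\xi)$.

Its derived direct image on $\mathcal C^j$ is $(Q_j[-1])^{\otimes m}$, because $H^0(\xi^{-1}(\sum x_c))=0$. By the sign rule, the $\mathfrak S_m$-invariant part of this complex is $\bigwedge^mQ_j[-m]$.

Finally, the map $\mathrm{id}\otimes e^{\otimes(j-i)}:E^{\otimes i}\to E^{\otimes j}$ is induced by pullback and the natural inclusion of the pullback of $\mathcal L_i$ in $\mathcal L_j$. This gives the last assertion. ∎

Put $P(\xi)=(F_1/F_0)(\xi)$. By Lemma 3.2 and (2.1),
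$$\textstyle P(\xi)[m]\otimes\det V\simeq\operatorname{Cone}\Big(\bigwedge^{m-1}V\to R\pi_*(\bigwedge^{m-2}M_1\otimes L)\Big),\tag{3.3}$$
where the arrow is the Koszul map, up to sign. By (2.3), each fibre of $P(\xi)\otimes\det V$ has cohomology $K_{m-2,1}$ in degree $m$ and $K_{m-3,2}$ in degree $m+1$, and no other cohomology.

### 3.3. The cancellation

**Proposition 3.3.** *The inclusions $F_0\subset F_{m-1}$ and $F_1\subset F_{m-2}$ are quasi-isomorphisms.*

*Proof.* A perfect complex with acyclic fibres is acyclic, so we may assume that $S$ is a point.

Let $v_x\in V^\vee\otimes L_x$ be evaluation at $x$. These vectors span $V^\vee$ as $x$ ranges over any dense open subset of $C$. At distinct points $x_1,\dots,x_j$ we have $Q_j=V^\vee/\langle v_{x_1},\dots,v_{x_j}\rangle$. Hence $\phi\in\bigwedge^mV^\vee$ maps to zero in $\bigwedge^mQ_j$ exactly when
$$\phi\wedge v_{x_1}\wedge\dots\wedge v_{x_j}=0.\tag{3.4}$$

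*The first inclusion.* By Lemma 3.2, (2.1) and (2.2),
$$\textstyle F_0[m]\simeq\bigwedge^mV^\vee,\qquad F_{m-1}[m]\simeq(\det V)^{-1}\otimes\bigwedge^{m-1}V .$$
These are vector spaces of the same dimension. The map between them is injective by (3.4), because the pairing $\bigwedge^mV^\vee\otimes\bigwedge^{m-1}V^\vee\to\det V^\vee$ is perfect.

*The second inclusion.* Put $p=m-2\ge1$ and $G(\xi)=(F_p/F_1)(\xi)$. We show in three steps that $G(\xi)$ is acyclic.

**Step 1: $H^k(G(\xi))=0$ for $k<m$.** By Lemma 3.2, $F_1$ and $F_p$ have no cohomology in degrees below $m$. So it suffices to prove that $H^m(F_1)\to H^m(F_p)$ is injective.

This map sends $\sigma\in H^0(C,\bigwedge^mQ_1)$ to the section $\frac1p\sum_{i=1}^p\sigma(x_i)$ of $\bigwedge^mQ_p$. For $0\le i\le p$ define
$$w_i(x_0,\dots,x_p)=\sigma(x_i)\wedge v_{x_0}\wedge v_{x_1}\wedge\dots\wedge v_{x_p}.$$
The element $\sigma(x_i)$ is defined modulo $v_{x_i}$, and $m+p+1=n$. So $w_i$ is a well-defined section of $\det V^\vee\otimes L^{\boxtimes(p+1)}$ on $C^{p+1}$. A permutation $\tau$ of the variables sends $w_i$ to $\operatorname{sgn}(\tau)\,w_{\tau(i)}$.

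Suppose that $\sigma$ maps to zero. Then $w_1+\dots+w_p=0$. Permuting the variables gives $\sum_{i\ne k}w_i=0$ for every $k$. Thus all the $w_i$ are equal, and $p\,w_0=0$. Letting $x_1,\dots,x_p$ vary, we obtain $\sigma(x_0)\wedge v_{x_0}=0$. By (3.4), $\sigma=0$.

**Step 2: $H^k(G(\xi))=0$ for $k>m$.** Apply Lemma 3.1 with $i=1$ and $j=m-2$. It shows that $H^k(G(\xi))$ is dual to $H^{2m-k}(G(\xi^{-1}))$. The latter vanishes by Step 1 for the good pair $(C,\xi^{-1})$.

**Step 3: $G(\xi)$ has Euler characteristic zero.** Let $\mathcal Z\subset C\times C_p$ be the universal divisor, and consider the line bundle $(L\boxtimes\det L^{[p]})(-\mathcal Z)$. Its derived direct image on $C_p$ is $M_p\otimes\det L^{[p]}$. By (2.2) applied to $L(-x)$, its derived direct image on $C$ is $\bigwedge^pM_1\otimes L$. By (2.1) and Lemma 3.2, $F_p$ and $F_1$ therefore have the same Euler characteristic. ∎

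**Proof of Theorem B(1).** Proposition 3.3 gives
$$F_1/F_0\ \simeq\ F_{m-2}/F_0\ \simeq\ (F_{m-1}/F_{m-2})[-1].$$
Combining this with Lemma 3.1, we obtain
$$P(\xi)\simeq P(\xi^{-1})^\vee\otimes\lambda^{-1}[-2m-1].\tag{3.5}$$
Now take $S$ to be a point, take cohomology in degree $m$, and use (3.3). ∎

The morphisms defining (3.3) and (3.5) come from canonical maps of complexes of sheaves, the Künneth formula and relative duality. So both isomorphisms also hold for the universal family over the open substack $\mathsf U\subset\mathsf R_g$ of good Prym curves.

## 4. The sign of the duality

**Proof of Theorem B(2).** We may take $S$ affine. Let $\xi=\eta$, and identify $\eta$ with $\eta^{-1}$. Put
$$H_1=F_1/F_0\ \subset\ H_2=F_{m-2}/F_0\ \subset\ H=F_{m-1}/F_0 .$$
Then $b$ induces a chain map $H\otimes H\to T$ that vanishes on $H_1\otimes H_2$ and on $H_2\otimes H_1$.

Replace $b$ by its graded symmetrization, so that $b(x,y)=(-1)^{|x||y|}b(y,x)$. This preserves the vanishing. It does not change the pairings induced on the cohomology of any fibre, since (3.2) is graded-symmetric and cup product is graded-commutative on cohomology. In particular $b$ still pairs $H/H_2$ perfectly with $H_1$.

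Choose a complex $P=[P^m\xrightarrow{d}P^{m+1}]$ of finitely generated projective modules and a quasi-isomorphism $i:P\to H_1$. By Proposition 3.3, $H$ is acyclic. So there is a map $h:P\to H$ of degree $-1$ with $i=dh+hd$. Define
$$\beta(x,y)=b(hx,iy).$$
Since $b(iP,iP)=0$, we have
$$d\beta(x,y)+\beta(dx,y)+(-1)^{|x|}\beta(x,dy)=0.\tag{4.1}$$
Thus $\beta$ is a cocycle of degree $-1$ in $\operatorname{Hom}(P\otimes P,T)$.

The pairing $\beta$ is perfect on the cohomology of every fibre. Indeed, $h$ induces maps $H^k(P)\to H^{k-1}(H/H_2)$. Their composites with the connecting isomorphisms $H^{k-1}(H/H_2)\to H^k(H_2)$ are induced by $i$. These composites are isomorphisms by Proposition 3.3.

Next put
$$\beta^t(x,y)=(-1)^{|x||y|}\beta(y,x),\qquad\gamma(x,y)=(-1)^{|x|}b(hx,hy).$$
Using $i=dh+hd$ and the symmetry of $b$, we find
$$d\gamma(x,y)-\gamma(dx,y)-(-1)^{|x|}\gamma(x,dy)=(-1)^{|x|}b(ix,hy)-b(hx,iy)=(\beta^t-\beta)(x,y).$$
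So the cohomology class of $\beta$ is invariant under transposition.

As $P\otimes P$ is a bounded complex of projectives, this class has a representative with values in $\lambda^{-1}[-2m]\simeq T$. Average that representative with its transpose, and call the result $\beta$ again. For $x,y\in P^m$, equation (4.1) and the equality $\beta=\beta^t$ now give
$$\beta(y,dx)=\beta(dx,y)=(-1)^{m+1}\beta(x,dy).\tag{4.2}$$

Near a given point $s\in S$ we may choose $P$ free with $d(s)=0$. Perfectness then shows that $\beta$ identifies $P^{m+1}$ with $(P^m)^\vee\otimes\lambda^{-1}$ near $s$. Under this identification, (4.2) says that $d$ is $(-1)^{m+1}$-symmetric. Together with (3.3), this proves the assertion. ∎

## 5. The parity: proof of Theorem A

Let $m=2l$ with $l\ge2$. Skew-symmetric matrices have even rank. By Theorem B(2), the parity of $\nu$ is therefore constant on the connected stack $\mathsf U$. It remains to find the parity of the generic value $r$ of $\nu$.

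On all of $\mathsf R_g$ we have vector bundles $R_k=\pi_*L^k$, with $R_0=\mathcal O$ and $R_1=V$. Define the line bundle
$$\Theta=\bigotimes_{k=0}^{m-1}\det\Big({\textstyle\bigwedge^{m-1-k}}V\otimes R_k\Big)^{(-1)^k}.$$
On $\mathsf U$, the exact sequences $0\to\bigwedge^jM_1\to\bigwedge^jV\to\bigwedge^{j-1}M_1\otimes L\to0$ and (3.3) show that $\Theta$ is the inverse of the determinant of $P(\eta)[m]$. The twist by $\det V$ has no effect, because $P(\eta)$ has rank zero.

**Lemma 5.1.** *There is a line bundle $B$ on $\mathsf R_g$ with $\Theta\cong B^{2}\otimes\lambda^{r}$.*

*Proof.* The stack $\mathsf R_g$ is smooth, so line bundles and isomorphisms between them extend across closed substacks of codimension at least two. By Lemma 2.1 we may work on $\mathsf U$.

Let $\mathcal K=\mathcal H^m(P(\eta))$ and $\mathcal Q=\mathcal H^{m+1}(P(\eta))$. Let $\mathcal Q'$ be $\mathcal Q$ modulo torsion. After removing another closed substack of codimension at least two, $\mathcal K$ and $\mathcal Q'$ are locally free of rank $r$. Then
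$$\Theta\cong\det\mathcal Q'\otimes(\det\mathcal K)^{-1}\otimes\mathcal O\Big(\sum_Z\ell_Z\,Z\Big),$$
where $\ell_Z$ is the length of the torsion of $\mathcal Q$ at the generic point of the prime divisor $Z$, computed on an étale chart.

Over a discrete valuation ring with uniformizer $t$, a skew-symmetric matrix is congruent to a sum of a zero block and blocks $\begin{pmatrix}0&t^a\\-t^a&0\end{pmatrix}$. So every $\ell_Z$ is even. Finally, (3.5) gives $\mathcal K\cong\mathcal Q'^\vee\otimes\lambda^{-1}$. We may therefore take $B=\det\mathcal Q'\otimes\mathcal O(\sum\frac12\ell_ZZ)$. ∎

We evaluate this identity at a point of $\mathsf R_g$ that has an involution. The point need not be good, since the identity holds on the whole stack.

Let $c:C\to\Gamma$ be a double cover of an elliptic curve with $c_*\mathcal O_C=\mathcal O\oplus A^{-1}$ and $\deg A=n$. Then $C$ has genus $g$. Let $\eta_0$ have order two on $\Gamma$, and put $\eta=c^*\eta_0$. This bundle is nontrivial, because $c_*\eta$ has no sections. The covering involution $\sigma$ acts on $\eta$ and preserves the trivialization of $\eta^2$. It therefore acts as an involution on the fibre at $(C,\eta)$ of every vector bundle on $\mathsf R_g$.

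It acts trivially on $B^2$. It acts on $\lambda$ by $(-1)^{g-1}=-1$. By Lemma 5.1, **it acts on $\Theta$ by $(-1)^r$.**

We now compute this sign directly. We have $K_C\cong c^*A$, and the natural actions of $\sigma$ on the two sides differ by a sign, as one sees at a fixed point. Hence, for $k\ge1$,
$$R_k=H^0(A^k\otimes\eta_0^k)\oplus H^0(A^{k-1}\otimes\eta_0^k).$$
The summands have dimensions $kn$ and $(k-1)n$, and $\sigma$ acts on them by $(-1)^k$ and $(-1)^{k-1}$. In particular $\sigma=-1$ on $V$.

Since $m$ is even, the $(-1)$-eigenspace of $\bigwedge^{m-1-k}V\otimes R_k$ has dimension $kn\binom n{m-1-k}$ for $k\ge1$. For $k=0$ it has dimension $\binom n{m-1}$. As $n=4l-1$ is odd, we obtain
$$r\equiv\binom{2m-1}{m-1}+\sum_{i=0}^{l-1}\binom{4l-1}{2i}\pmod2 .$$
By Lucas' theorem the sum is congruent to $\sum_{i=0}^{l-1}\binom{2l-1}{i}=2^{2l-2}$, which is even. Hence
$$r\equiv\binom{2m-1}{m-1}=\frac12\binom{2m}{m}\pmod 2 .$$
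The $2$-adic valuation of $\binom{2m}m$ is the number of ones in the binary expansion of $m$. So $r$ is odd exactly when $m$ is a power of two.

In that case $r\ge1$. The group $K_{m-3,2}$ is the pointwise middle cohomology of a complex of vector bundles on $\mathsf R_g$, so its dimension is upper semicontinuous. It is therefore nonzero at every point. ∎

## 6. Pencils on a general double cover

Let $(C,\eta)$ be a general Prym curve of genus $g=2m\ge6$. Let $f:\widetilde C\to C$ be its étale double cover, with involution $\iota$ and genus $\tilde g=2g-1$. Let $\mathcal H$ be the reduced Hurwitz divisor of curves with a $g^1_g$ in the moduli stack $\mathsf M_{\tilde g}$.

**Proposition 6.1.** *The multiplicity of $\mathcal H$ at $\widetilde C$ is at most $\frac12\binom{2m}{m}$.*

The proof rests on the absence of plane models with a totally tangent conic. In genus six, the existence of such a model is the divisorial condition of [FGSV] that motivates the construction in [Br].

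**Lemma 6.2.** *Let $C$ be a general curve of genus $g=2m$, and let $Q\subset\mathbb P^2$ be a reduced conic. There is no morphism $u:C\to\mathbb P^2$ with $d=\deg u^*\mathcal O(1)\le g$ such that:*

- *$u(C)$ lies neither in a line nor in $Q$, and avoids $\operatorname{Sing}Q$;*
- *all multiplicities of the divisor $u^*Q$ are even.*

*Proof.* Suppose first that $u$ is not birational onto its image. A general curve is not a nontrivial cover of a curve of positive genus, so $u(C)$ is rational. Then $C$ has a pencil of degree at most $d/2\le m$, which is impossible.

Now let $W\subset|\mathcal O_{\mathbb P^2}(d)|$ be an irreducible family of images of birational maps with the stated properties, where the genus $g$ curve $C$ may vary. After shrinking $W$ and making an étale base change, we may assume that $W$ is smooth and that the maps $u$ form a family. We may also assume that $u^*Q=\sum_{i=1}^s m_ip_i$ for disjoint sections $p_i$. Since $m_i\ge2$, we have $s\le d$.

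Lift a tangent vector of $W$ locally to vector fields on the family that are tangent to the $p_i$, and apply $du$. This gives a well-defined section of the rank one sheaf
$$\mathcal N=u^*T_{\mathbb P^2}(-\log Q)\big/T_C(-\textstyle\sum p_i),\qquad\deg\mathcal N=d+2g-2+s\le 2d+2g-2 .$$
At a general point of $C$, this section is the normal displacement of the reduced plane curve $u(C)$. So it is nonzero there whenever the tangent vector is nonzero. Hence
$$\dim W\le h^0(\mathcal N/\text{torsion})\le2d+g-1 .$$

The stabilizer of $Q$ in $\mathrm{PGL}_3$ has dimension at least three. It acts on the set of these plane curves with finite stabilizers. The curves $C$ that occur therefore depend on at most $2d+g-4\le3g-4$ moduli. ∎

**Proof of Proposition 6.1.**

*The pencils.* Let $\varphi:\widetilde C\to\mathbb P^1$ be nonconstant of degree $d\le g$. Define
$$u:C\to\operatorname{Sym}^2\mathbb P^1=\mathbb P^2,\qquad u(f(x))=\varphi(x)+\varphi(\iota x).$$
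Then $\deg u^*\mathcal O(1)=d$. Let $Q$ be the diagonal conic. If $u(C)\subset Q$, then $\varphi$ descends to a pencil on $C$ of degree at most $m$, which is impossible. The conic $Q$ pulls back to twice the diagonal of $\mathbb P^1\times\mathbb P^1$, and $f$ is étale. So $u^*Q$ has even multiplicities. By Lemma 6.2, $u(C)$ is a line.

This line is not of the form $a+\mathbb P^1$, because both $\varphi$ and $\varphi\circ\iota$ are nonconstant. It therefore consists of the orbits of an involution of $\mathbb P^1$. In a suitable coordinate $z$ we have $\varphi\circ\iota=-\varphi$. Thus $\varphi$ is a rational section of $\eta$, and
$$\operatorname{div}\varphi=f^*(Z-Y),\qquad\eta\cong\mathcal O(Z-Y),$$
where $Z,Y$ are disjoint and effective of degree $d/2$. Since $(C,\eta)$ is good, $d=2m$.

It follows that every $g^1_g$ on $\widetilde C$ is base point free and arises from such a pair $(Z,Y)$. These pairs are finite in number by Lemma 2.1. They are the intersection points of two translates of $C_m$ in the Jacobian. By Poincaré's formula there are at most $g!/(m!)^2$ of them. The pairs $(Z,Y)$ and $(Y,Z)$ give the same pencil, so there are at most $\frac12\binom{2m}m$ pencils.

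*Each pencil has $h^1(\varphi^*T_{\mathbb P^1})=1$.* Using the invariant vector field $z\partial_z$, we decompose
$$f_*\varphi^*T_{\mathbb P^1}=\mathcal O_C(Z+Y)\oplus\mathcal O_C(2Z)$$
into its invariant and anti-invariant parts. The map
$$H^1(T_{\widetilde C})\to H^1(\varphi^*T_{\mathbb P^1})\tag{6.1}$$
is surjective and $\iota$-equivariant. Its kernel consists of the first-order deformations of $\widetilde C$ to which $\varphi$ extends.

Apply generic smoothness to the reduced space of tuples $(C,\eta,Z,Y)$ over $\mathsf R_g$. Since $(C,\eta)$ is general, $(Z,Y)$ extends to every first-order deformation of $(C,\eta)$, and so does $\varphi$. Thus (6.1) vanishes on the invariant part. Hence $H^1(\mathcal O_C(Z+Y))=0$.

Suppose that $h^0(\mathcal O_C(2Z))\ge3$. A net in $|2Z|$ containing $2Z$ and $2Y$ would then define a nondegenerate map $C\to\mathbb P^2$ of degree $g$. Two lines would pull back to the disjoint divisors $2Z$ and $2Y$, contradicting Lemma 6.2. So $h^0(\mathcal O_C(2Z))=2$, and $h^1(\mathcal O_C(2Z))=1$.

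*Conclusion.* Let $\mathcal G^1_g$ be the relative space of pencils of degree $g$ over the Kuranishi space of $\widetilde C$. It is proper over that space, and it is smooth of dimension $2\tilde g+2g-5=3\tilde g-4$ [ACG, Ch. XXI]. At each pencil on $\widetilde C$, the image of the differential of the projection is the kernel of (6.1). This kernel has dimension $3\tilde g-4$, so the projection is an immersion there. The germ of $\mathcal H$ at $\widetilde C$ is therefore a union of at most $\frac12\binom{2m}m$ smooth hypersurface germs. ∎

## 7. Proof of Theorem C

Divisor classes are now written additively, with rational coefficients, on the moduli stacks. We put $\kappa=12\lambda-\delta$, where $\delta$ is the total boundary.

### 7.1. Restricting a divisor to a family contained in it

**Lemma 7.1.** *Let $Y$ be a smooth projective variety. Let $\chi:Y\to\overline{\mathsf M}_h$ be given by a family of stable curves with smooth general fibre. Let $D$ be an effective divisor on $\overline{\mathsf M}_h$, of multiplicity $\mu$ at $\chi(y)$ for general $y\in Y$. Then*
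$$\chi^*\Big(D+\frac{\mu}{h-1}\,\kappa\Big)$$
*is pseudo-effective.*

*Proof.* The case $\mu=0$ is clear. Otherwise the $(\mu-1)$-jet of an equation of $D$ pulls back to zero. Its $\mu$-jet therefore gives a nonzero section of $\chi^*(\operatorname{Sym}^\mu\Omega_{\overline{\mathsf M}_h}\otimes\mathcal O(D))$. The natural map $\Omega_{\overline{\mathsf M}_h}\to\pi_*\omega^2$ is an isomorphism over smooth curves. So we obtain a nonzero section of $(\pi_*\omega^2)^{\otimes\mu}\otimes\chi^*\mathcal O(D)$ on $Y$.

Let $W$ be the $\mu$-fold fibre product of the family over $Y$. It is integral and projective. Let $\omega_i$ be the relative dualizing class of the $i$-th factor. The section just constructed shows that $\chi^*D+2\sum\omega_i$ is effective on $W$.

Each $\omega_i$ is nef, by Arakelov's theorem [ACG, Ch. XIV]. Hence the class
$$\Big(\chi^*D+2\sum_i\omega_i\Big)\cdot\omega_1\cdots\omega_\mu$$
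is a limit of classes of effective rational cycles. Its direct image on $Y$ is
$$(2h-2)^\mu\chi^*D+2\mu(2h-2)^{\mu-1}\chi^*\kappa .$$
Dividing by $(2h-2)^\mu$ proves the lemma. ∎

### 7.2. The known classes

Let $\overline{\mathsf R}_{16}$ be the stack of admissible double covers. It has maps $\rho$ to $\overline{\mathsf M}_{16}$ and $\chi$ to $\overline{\mathsf M}_{31}$, recording the base curve and the cover. As in [FL], its boundary classes are the following.

- The classes $\delta_0',\delta_0'',\delta_0^{\rm ram}$ lie over $\delta_0$, and $\rho^*\delta_0=\delta_0'+\delta_0''+2\delta_0^{\rm ram}$.
- For $1\le i\le15$, the class $\delta_i$ corresponds to reducible curves with $\eta$ nontrivial only on a component of genus $i$.
- For $1\le i\le8$, the class $\delta_{i:16-i}$ corresponds to reducible curves with $\eta$ nontrivial on both components.

For $i\ge1$, the class $\rho^*\delta_i$ is the sum of the boundary classes lying over it. Counting the nodes of the cover gives
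$$\chi^*\delta_0=2\delta_0'+2\delta_0''+\delta_0^{\rm ram}+2\sum_i\delta_{i:16-i},\qquad\chi^*\delta_j=2\delta_{16-j}\quad(1\le j\le15).$$
The dualizing sheaf of the cover is the pullback of that of the base, so $\chi^*\kappa=2\rho^*\kappa$. It follows that
$$\chi^*\lambda=2\lambda-\tfrac14\delta_0^{\rm ram}.$$

We use three published results.

**(a)** [FL, Theorems 1.5 and 6.1]. The canonical class of the coarse space $\overline{\mathcal R}_{16}$ is
$$K=\rho^*(13\lambda-2\delta-\delta_1)+\delta_0^{\rm ram}.$$
Pluricanonical forms on its smooth locus extend to any desingularization. So it suffices to prove that $K$ is big. Explicitly, $K$ is $13\lambda$ minus a sum of boundary classes. The coefficient is $3$ for $\delta_0^{\rm ram},\delta_1,\delta_{15},\delta_{1:15}$, and $2$ for all the others.

**(b)** [HM]. The closure of the Hurwitz divisor in genus $2k-1$ has class
$$\frac{(2k-4)!}{k!\,(k-2)!}\Big(6(k+1)\lambda-k\delta_0-\sum_{j\ge1}3j(2k-1-j)\delta_j\Big).$$
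For $k=16$ this is
$$\overline{\mathcal H}=2674440\Big(\tfrac{51}{8}\lambda-\delta_0-\sum_{j=1}^{15}\tfrac{3j(31-j)}{16}\delta_j\Big).$$

**(c)** [EH, Theorem 2]. In genus $2d-2$, the Petri divisor is an effective divisor whose class is a positive multiple of $(6d^2+d-6)\lambda-\sum f_i\delta_i$. Here $f_0=d(d-1)$, $f_1=(2d-3)(3d-2)$, and $f_i\ge f_0$ for all $i$. For $d=9$ the class begins $489\lambda-72\delta_0-375\delta_1$.

### 7.3. The computation

Choose a smooth projective variety $Y$ with a generically finite surjection to $\overline{\mathsf R}_{16}$. Pseudo-effectivity and bigness can be checked on $Y$. All decimals below are exact.

By Proposition 6.1, the multiplicity $\mu$ of $\overline{\mathcal H}$ along the image of $\chi$ is at most $\frac12\binom{16}8=6435$. By Lemma 7.1, the class $\chi^*(\overline{\mathcal H}+\frac\mu{30}\kappa)$ is pseudo-effective. The correction term adds at most
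$$12\cdot\frac{6435}{30}=2574<\frac{2674440}{1000}$$
to the coefficient of $\lambda$.

Divide by $2674440$, and add nonnegative multiples of $\lambda$ and of boundary classes. We find that
$$\begin{aligned}D_1&=\chi^*\Big(6.376\,\lambda-\delta_0-5\sum_{j\ge1}\delta_j\Big)\\&=12.752\,\lambda-2(\delta_0'+\delta_0'')-2.594\,\delta_0^{\rm ram}-2\sum_i\delta_{i:16-i}-10\sum_{i\ge1}\delta_i\end{aligned}$$
is pseudo-effective.

Since $489/72<6.792$ and $375/72>5$, result (c) shows that
$$D_2=\rho^*\Big(6.792\,\lambda-\delta_0-5\delta_1-\sum_{i\ge2}\delta_i\Big)$$
is pseudo-effective as well.

Put $D=0.71\,D_1+0.58\,D_2$. Its coefficients compare with those of $K$ as follows.

| class | coefficient in $D$ | coefficient in $K$ |
|---|---|---|
| $\lambda$ | $12.99328$ | $13$ |
| $\delta_0',\ \delta_0''$ | $-2$ | $-2$ |
| $\delta_0^{\rm ram}$ | $-3.00174$ | $-3$ |
| $\delta_{1:15}$ | $-4.32$ | $-3$ |
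| $\delta_{i:16-i},\ 2\le i\le 8$ | $-2$ | $-2$ |
| $\delta_1,\ \delta_{15}$ | $-10$ | $-3$ |
| $\delta_i,\ 2\le i\le14$ | $-7.68$ | $-2$ |

Therefore
$$K=0.00672\,\lambda+D+(\text{an effective boundary divisor}).$$
The class $\lambda$ is big and $D$ is pseudo-effective, so $K$ is big. By (a), $\overline{\mathcal R}_{16}$ is of general type. ∎
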